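\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\varphi}
\newcommand{\fm}[1]{\langle #1\rangle}

\begin{document}

\title[Moduli spaces of bundles of type $B_n$]
{Moduli spaces of bundles of type $B_n$ are not stably rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge2$ and a very general Riemann surface of genus at least $30n-14$, both components of the moduli space of $SO(2n+1)$-bundles, and the corresponding Hitchin phase spaces, are shown not to be stably rational. Every unirational parametrization of them has even degree.
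\end{abstract}
\subjclass{14H60, 14E08, 14H70, 11E81, 05C70}
\keywords{Orthogonal bundle, Hitchin system, stable rationality, Pfister form, Petersen graph}
\maketitle
\tableofcontents

\section{Introduction}

Lax operator algebras \cite{KS} grew out of Krichever's description \cite{Kr} of Hitchin systems \cite{Hi} by Tyurin's parameters \cite{Ty}. They were constructed first for the classical Lie algebras, then for $G_2$ \cite{ShG2}, and then for all semisimple Lie algebras; see the survey \cite{ShS}. Their relation to matrix divisors of $G$-bundles is studied in \cite{ShM}. One aim of this theory is to put explicit coordinates on moduli spaces of $G$-bundles and on the phase spaces of Hitchin systems.

The best possible coordinates would be independent complex parameters which determine a generic bundle and are determined by it, rationally in both directions. They exist exactly when the moduli space is rational. King and Schofield \cite{KiS} proved rationality for vector bundles with fixed determinant of degree prime to the rank. Biswas and Hoffmann \cite{BH} obtained an analog for twisted symplectic bundles of odd degree. For any semisimple group the components of the moduli space are unirational, by uniformization \cite{KNR,DS}. The classical obstruction to rationality, the unramified Brauer group, was computed for $PGL_r$-bundles in \cite{BHH} and found to vanish. We know of no published result that decides the question for $SO(N)$, $N\ge5$.

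Here we answer it in the negative for the whole series $B_n$, $n\ge2$. On a very general curve of genus $g\ge30n-14$, neither component of the moduli space of $SO(2n+1)$-bundles is stably rational, or even retract rational. Moreover, every unirational parametrization has even degree (Theorem~\ref{T:main}). Hence no refinement of the Tyurin parameters gives rational coordinates for these Hitchin systems.

The obstruction is a $2n$-fold Pfister form attached to a bundle on a degenerating curve. A combinatorial property of the dual graph makes this form constant along rational families. An arithmetic construction at the prime $2$ shows that it can be nonzero.

The general strategy descends from the degeneration method of Voisin \cite{Vo} and Colliot-Th\'el\`ene--Pirutka \cite{CP}. As in \cite{CO,Sc}, we use a class which vanishes wherever it might otherwise ramify. Combinatorial obstructions arising from maximal degenerations also appear in \cite{EGS}, and nonvanishing is detected in mixed characteristic in \cite{BE}. The graph property we need is indecomposability of $r$-graphs \cite{Se}. Obtaining it from the Petersen graph with a repeated perfect matching is Rizzi's idea \cite{Ri}. We assemble our own graph, since it must also carry quadratic forms.

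In Section~\ref{S:graphs} we introduce systems of quadratic forms on weighted graphs and state the existence result for them (Theorem~\ref{T:graph}). Its proof occupies Appendix~\ref{S:A}.

In Section~\ref{S:bundles} we attach such forms to orthogonal bundles on a degenerate curve and single out the special bundles. Two lemmas of that section are proved in Appendix~\ref{S:B}.

In Section~\ref{S:families} we show that the Pfister form of a special bundle does not change in a rational family (Theorem~\ref{T:inv}).

In Section~\ref{S:main} we deduce the main theorem. Section~\ref{S:concl} lists the cases left open, among them $G_2$.

\section{Quadratic forms on weighted graphs}\label{S:graphs}

Throughout, $N=2n+1\ge5$. Fields contain $\Qb$, except for residue fields in Appendix~\ref{S:A}. Thus $\fm{c,c}$ is hyperbolic, and $2=0$ in the Witt ring $W$. We use the following standard facts \cite{Lam}.
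\begin{itemize}
\item Forms of the same dimension with the same Witt class are isometric.
\item A Pfister form is anisotropic or hyperbolic.
\item An anisotropic form stays anisotropic in an extension of odd degree.
\item Over a complete discretely valued field with uniformizer $\varpi$, an anisotropic form is $q'\perp\fm{\varpi}q''$, with $q',q''$ unimodular. Their reductions, the first and second residues, are anisotropic and unique up to isometry.
\item (Milnor) A class in $W(\ka(\xi))$ whose second residues vanish at all closed points of $\A^1$ lies in $W(\ka)$.
\end{itemize}

For a form $q$ of dimension $N$ put $\pi(q)=\perp_i\Lambda^{2i}q$. If $q=\fm{c_1,\dots,c_N}$, then
\begin{equation}\label{E:pi}
\pi(q)=\fm{1,c_1c_2}\otimes\fm{1,c_1c_3}\otimes\dots\otimes\fm{1,c_1c_N}.
\end{equation}
We regard this Pfister form as an element of $W$. It does not change when $q$ is scaled. It vanishes if $q$ is isotropic, since then we may take $c_1=c_2$.

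A \emph{weighted graph} is a finite graph without loops, with odd positive integers $k_e$ on its edges such that $\sum_{e\ni v}k_e=N$ at each vertex $v$. Multiple edges are allowed. All valences are then odd. For a set $S$ of vertices, $\partial S$ is the set of edges with exactly one end in $S$. For a function $l$ on the edges, $l(\partial S)$ is the sum of its values on $\partial S$.

A \emph{splitting} consists of integers $0\le l_e\le k_e$ and $0<N'<N$ such that
\begin{equation}\label{E:split}
l(\partial S)\ge N',\qquad (k-l)(\partial S)\ge N-N'\qquad\text{whenever $|S|$ is odd.}
\end{equation}
If $|S|$ is odd and $k(\partial S)=N$, for instance if $S$ is one vertex, both inequalities are equalities.

A \emph{system of forms} on a weighted graph consists of a form $q$ of dimension $N$ and forms $\vp_e$ of dimensions $k_e$ such that
\begin{equation}\label{E:system}
\perp_{e\ni v}\vp_e\cong q\qquad\text{for every vertex }v.
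\end{equation}

\begin{theorem}\label{T:graph}
There is a connected weighted graph $\Ga$, with all valences at least $3$ and first Betti number $15N-29$, such that
\begin{itemize}
\item[$1^\circ$] $\Ga$ has no splitting;
\item[$2^\circ$] over some field $F_0\supset\Qb$ there is a system of forms on $\Ga$ with $\det q=1$ and $\pi(q)\ne0$.
\end{itemize}
\end{theorem}

The graph is a chain of blocks, each made of two Petersen graphs. A block forces a splitting to treat three given edges alike. The forms are found over a $2$-adic field, by identifying the edges of the Petersen graph with the nonzero vectors of $\FF_4^2$. The proof is given in Appendix~\ref{S:A}. From now on $\Ga$ denotes this graph.

\begin{lemma}\label{L:unr}
For any system of forms on $\Ga$ over a field $\ka$, the second residue of $\pi(q)$ vanishes at every discrete valuation of $\ka$ trivial on $\Qb$.
\end{lemma}

\begin{proof}
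We may assume that $\ka$ is complete. If $q$ is isotropic, then $\pi(q)=0$. Otherwise all $\vp_e$ are anisotropic too. Let $\bar q',\bar q''$ and $\bar\vp_e',\bar\vp_e''$ be the first and second residue forms. Each of these two families satisfies \eqref{E:system}.

Add the relations for the vertices of a set $S$ of odd cardinality. Since $2=0$, we get
\[
\sum_{e\in\partial S}\bar\vp_e'=\bar q',\qquad \sum_{e\in\partial S}\bar\vp_e''=\bar q''
\]
in the Witt ring of the residue field. The right-hand sides are anisotropic. So $l_e=\dim\bar\vp_e''$ and $N'=\dim\bar q''$ satisfy \eqref{E:split}. As $\Ga$ has no splitting, $N'$ is $0$ or $N$. Hence $q$ is similar to a unimodular form, and $\pi(q)$ is unimodular.
\end{proof}

\section{Orthogonal bundles on a degenerate curve}\label{S:bundles}

For a field $\ka$ put $\ka\{t\}=\bigcup_m\ka((t^{1/m}))$, with the valuation $\nu$ such that $\nu(t)=1$. The field $K=\Qb\{t\}$ is algebraically closed of the cardinality of the continuum, so it is isomorphic to $\C$.

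Fix $g\ge15N-29=30n-14$. Add edges to $\Ga$, between two distinct vertices, until the first Betti number is $g$. Call the new edges \emph{idle}, and put $k_e=N$ for them. Let $X_0$ be a stable curve over $\Qb$ with the enlarged dual graph and with components $X_v\cong\PP^1$.

Take an \'etale chart of $\overline{\mathcal M}_g$ at $X_0$, with coordinates that include the smoothing parameters of the nodes. Substitute for the coordinates algebraically independent series of order one in $\Qb[[t]]$. We get a regular family $\X$ over $\Qb[[t]]$ with special fibre $X_0$. Its generic fibre gives a curve $\Sigma$ over $K$ which maps to the generic point of $\mathcal M_g$.

Call a $\Q$-valued field $(L,\nu)$ containing $K$ \emph{admissible} if it is an increasing union of discretely valued subfields $L_m\supset\Qb((t^{1/m}))$ with uniformizers $t^{1/m}$ and a common residue field $\ka$. The fields $\ka\{t\}$ are admissible.

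For any $\Q$-valued extension of $K$ and a nonzero element $f$ of it, let $\bar f$ be the residue of $ft^{-\nu(f)}$. The \emph{reduction} of a form $\fm{f_1,\dots,f_N}$ is $\fm{\bar f_1,\dots,\bar f_N}$. It is well defined up to isometry, because the powers of $t$ are squares.

Let $\OO_e$ be the local ring of $\X$ at the node $e$, and $x,y$ its parameters with $xy=t$. For admissible $L$, an element $f\in L\otimes_{\Qb[[t]]}\OO_e$ has an expansion
\begin{equation}\label{E:exp}
f=\sum_{j\in\Z}c_jx^j,\qquad c_j\in L,\qquad \nu(c_j)\ge\max(0,-j)-\mathrm{const}.
\end{equation}
For rational $\rho\in(0,1)$ put $\nu_{e,\rho}(f)=\min_j(\nu(c_j)+j\rho)$. This defines a valuation of $L(\Sigma)$ with residue field $\ka(\xi)$, where $\xi$ is the residue of $xt^{-\rho}$. For $f\ne0$ and $\rho$ outside a discrete subset of $(0,1)$, the minimum is attained at a single term. We call it the \emph{dominant} term.

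By a \emph{bundle} we mean an $SO(N)$-bundle. For a bundle $V$ on $\Sigma_L$, let $q_V$ be its generic fibre, a quadratic form over $L(\Sigma)$.

\begin{lemma}\label{L:res}
For each bundle $V$ on $\Sigma_L$ there are classes $q,\vp_e,\psi_e\in W(\ka)$ such that
\begin{itemize}
\item[$1^\circ$] the reduction of $q_V$ at $\nu_{e,\rho}$ has class $\vp_e+\fm{\xi}\psi_e$, for every rational $\rho\in(0,1)$;
\item[$2^\circ$] $\vp_e+\psi_e=q$ for every edge $e$;
\item[$3^\circ$] $\sum_{e\ni v}\psi_e=0$ for every vertex $v$.
\end{itemize}
\end{lemma}

The proof is in Section~\ref{SS:res}. The classes are determined by $1^\circ$ and $2^\circ$, so they are compatible with extensions of $L$.

To compute them, write $q_V=\fm{f_1,\dots,f_N}$ with $f_i\in L\otimes\OO_e$. Choose $\rho$ for which each $f_i$ has a dominant term $c_ix^{j_i}$. Then
\begin{equation}\label{E:compute}
q=\fm{\bar c_1,\dots,\bar c_N},\qquad \vp_e=\fm{\bar c_i:\ j_i\text{ even}}.
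\end{equation}
In particular $q$ is the class of a unique form of dimension $N$, and we can put $\pi(V)=\pi(q)\in W(\ka)$. If $\pi(V)\ne0$, the forms in \eqref{E:compute} are anisotropic. In that case $\dim\vp_e$ is independent of the choices.

We call $V$ \emph{special} if $\pi(V)\ne0$ and $\dim\vp_e=k_e$ for all edges $e$.

For a special bundle, $\psi_e=0$ on the idle edges and $\psi_e=q+\vp_e$ on the edges of $\Ga$. The valences of $\Ga$ are odd, so $3^\circ$ becomes $\sum\vp_e=q$, the sum being over the edges of $\Ga$ at $v$. Both sides have dimension $N$. Therefore \emph{a special bundle defines a system of forms on $\Ga$ over $\ka$}.

\begin{lemma}\label{L:cont}
Let $F=F_0\{t\}$, let $S$ be an affine $F$-variety, $\V$ a bundle on $\Sigma\times S$, and $s\in S(F)$. There is a number $R$ with the following property. Suppose that $L\supset F$ is admissible, and that the coordinates of $s'\in S(L)$ differ from those of $s$ by elements of valuation greater than $R$. Then the classes $q,\vp_e$ of $\V_{s'}$ are the images of those of $\V_s$.
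\end{lemma}

\begin{proof}
Fix $e$, and diagonalize $\V$ over the local ring of the generic point of $\Sigma\times s$. Multiplying by squares, we get entries $f_1,\dots,f_N\in F[S]\otimes\OO_e$ which are nonzero at $s$. The diagonalization is valid wherever some $f_0\in F[S]\otimes\OO_e$, nonzero at $s$, does not vanish. Fix $\rho$. For large $R$,
\[
\nu_{e,\rho}\bigl(f_i(s')-f_i(s)\bigr)>\nu_{e,\rho}\bigl(f_i(s)\bigr),\qquad 0\le i\le N.
\]
So the two bundles have the same reduction at $\nu_{e,\rho}$.
\end{proof}

\begin{lemma}\label{L:exist}
Let $F_0$ be the field of Theorem~\ref{T:graph}. Over $F_0\{t\}$ there are special bundles of both topological types $w_2\in\Z/2$.
\end{lemma}

The proof is in Section~\ref{SS:exist}.

\section{Rational families of bundles}\label{S:families}

\begin{theorem}\label{T:inv}
Let $F_0\supset\Qb$ be any field, and $F=F_0\{t\}$. Let $Z\subset\PP^1_F$ be an open set containing $0$ and $\infty$, and $\V$ a bundle on $\Sigma\times Z$. If $\V_0$ is special, then $\pi(\V_\infty)=\pi(\V_0)$.
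\end{theorem}

\begin{proof}
Put $\pi_0=\pi(\V_0)$, a nonzero element of $W(F_0)$. For real $r$ define a valuation of $F(z)$ by
\[
\nu_r\Bigl(\sum\gamma_mz^m\Bigr)=\min_m\bigl(\nu(\gamma_m)+mr\bigr).
\]
For rational $r$ it makes $F(z)$ an admissible field. Its residue field is $F_0(\zeta)$, where $\zeta$ is the residue of $zt^{-r}$. Let $V_r$ be the generic member of $\V$, considered over this valued field. Call $r\in\Q$ \emph{marked} if $V_r$ is special and $\pi(V_r)=\pi_0$.

By Lemma~\ref{L:cont}, all large $r$ are marked, and $\pi(V_r)=\pi(\V_\infty)$ for $r\ll0$. Since the real line is connected, it suffices to prove the following. Every real $r_0$ has a neighborhood $I$ in which either all rational points are marked or none is.

First we make \eqref{E:compute} uniform in $r$. Fix an edge $e$. Diagonalize the generic form of $\V$ with entries $f_i\in F[z]\otimes\OO_e$, and expand $f_i=\sum_jc_{ij}(z)x^j$. The $c_{ij}$ are polynomials of bounded degree whose coefficients satisfy the estimate in \eqref{E:exp}. Choose a rational $\rho$ such that, for every $i$, the minimum of $\nu_{r_0}(c_{ij})+j\rho$ is attained at a single $j=j_i$.

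These numbers depend continuously on $r_0$. They tend to infinity with $|j|$, locally uniformly in $r_0$. So the same $j_i$ serve for all $r$ in an interval $I$ around $r_0$. Thus \eqref{E:compute} holds for all rational $r\in I$, with the same polynomials $c_i=c_{ij_i}$ and the same exponents $j_i$. Doing this for every edge, we obtain:
\begin{itemize}
\item[$(*)$] if $V_r$ is special for one $r\in I$, then $V_{r'}$ is special for every $r'\in I$ with $\pi(V_{r'})\ne0$.
\end{itemize}

Next we compare the classes $\pi(V_r)$. Shrink $I$ so that, for $r>r_0$ in $I$, the value $\nu_r(c_i)$ is attained at one fixed monomial $\gamma_iz^{m_i}$ of $c_i$. For these $r$,
\[
\pi(V_r)=\pi^+:=\pi\fm{\bar\gamma_1\zeta^{m_1},\dots,\bar\gamma_N\zeta^{m_N}}\in W(F_0)\oplus\fm{\zeta}W(F_0).
\]
In the same way $\pi(V_r)$ is a fixed class $\pi^-$ for $r<r_0$. If $r_0$ is irrational, the monomials on the two sides are the same. Then $\pi^+=\pi^-$, and $(*)$ finishes the proof.

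Let $r_0$ be rational. Then $\bar\gamma_i\zeta^{m_i}$ is the lowest term of the reduction of $c_i$ at $\nu_{r_0}$. Hence $\pi^+$ is the image of $\pi(V_{r_0})$ in
\[
W\bigl(F_0((\zeta))\bigr)=W(F_0)\oplus\fm{\zeta}W(F_0).
\]
Likewise $\pi^-$ is its image in $W(F_0((\zeta^{-1})))$. If $r_0$ is marked, then $\pi^\pm=\pi_0$, and by $(*)$ all rational points of $I$ are marked.

Conversely, let some $r\ne r_0$ in $I$ be marked. Then $\pi(V_{r_0})$ has image $\pi_0$ in one of the two completions. So it is nonzero, and $V_{r_0}$ is special by $(*)$. Thus $V_{r_0}$ defines a system of forms on $\Ga$ over $F_0(\zeta)$. By Lemma~\ref{L:unr} and Milnor's theorem, $\pi(V_{r_0})$ lies in $W(F_0)$. It therefore equals $\pi_0$, and $r_0$ is marked.
\end{proof}

\section{Non-rationality}\label{S:main}

The moduli space of semistable $SO(2n+1)$-bundles on a curve has two irreducible components, distinguished by $w_2$ \cite{Ra}.

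\begin{theorem}\label{T:main}
Let $n\ge2$ and $g\ge30n-14$. Take a compact Riemann surface of genus $g$ whose point in $\mathcal M_g$ lies on no proper subvariety defined over $\Qb$. Let $M$ be either component of the moduli space of semistable $SO(2n+1)$-bundles on it.
\begin{itemize}
\item[$1^\circ$] For every dominant rational map $f:\A^m\dashrightarrow M$, all closed points of the generic fibre have even degree.
\item[$2^\circ$] $M$ is not retract rational. In particular, it is not stably rational.
\item[$3^\circ$] The phase space $T^*M^{\rm reg}$ of the Hitchin system is not stably rational. Every generically finite dominant rational map from an affine space to $M$ or to $T^*M^{\rm reg}$ has even degree.
\end{itemize}
\end{theorem}

In the terminology of \cite{Me}, assertion $1^\circ$ says that $M$ is not $2$-retract rational.

\begin{proof}
All the curves in the statement are conjugate under $\operatorname{Aut}\C$, and $K\cong\C$. So it suffices to treat the curve $\Sigma$ over $K$ of Section~\ref{S:bundles}. The group $SO(2n+1)$ has trivial center, so a generic stable bundle has no automorphisms \cite{Fa}. Hence every sufficiently small dense open set $U\subset M$ is an open substack of the smooth irreducible stack $\mathcal B$ of bundles of the given type. In particular it carries a universal bundle.

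Let $F=F_0\{t\}$, with $F_0$ as in Theorem~\ref{T:graph}. We claim that $U(F)$ contains a special bundle, for every such $U$. By Lemma~\ref{L:exist} there is one in $\mathcal B(F)$. Locally $\mathcal B$ is a quotient by a general linear group. So this bundle lifts to a point $s\in S(F)$, where $S$ is a smooth irreducible affine $K$-variety with a smooth map to $\mathcal B$. By Lemma~\ref{L:cont}, all points of $S(F)$ near $s$ are special. Since $F$ is henselian, these points are Zariski dense in $S$, by the implicit function theorem. Thus one of them maps to $U$.

Suppose that $1^\circ$ fails. Shrinking $U$, we find an open set $O\subset\A^m$ with $f:O\to U$, and a subvariety $Y\subset O$ which is finite \'etale of odd degree over $U$. Take a special $V\in U(F)$. The fibre of $Y$ over it contains a point $p$ over an extension $F'/F$ of odd degree.

The field $F$ is henselian, with divisible value group and residue characteristic zero. Hence $F'=F_0'\{t\}$, where $[F_0':F_0]$ is odd. So $\pi(V)$ stays nonzero over $F_0'$, and $V$ stays special.

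Join $p$ by a line to a point $p_0\in O(K)$, and pull back the universal bundle. By Theorem~\ref{T:inv} over $F'$, the bundle $f(p_0)$ has $\pi\ne0$. But this bundle is defined over $K$. Its form $q$ is therefore defined over $\Qb$ and is isotropic, so $\pi=0$. This contradiction proves $1^\circ$.

A retract rational variety receives a rational map from an affine space which has a rational section. So $1^\circ$ implies $2^\circ$.

Finally, $T^*M^{\rm reg}$ is birational to $M\times\A^{\dim M}$, so it is not stably rational. Suppose that an affine space maps onto it with odd degree. Restricting over $M\times\{c\}$, for general $c$, we get a point of odd degree in the generic fibre of the induced map to $M$. This contradicts $1^\circ$. The assertion about maps to $M$ is a special case of $1^\circ$.
\end{proof}

\section{Concluding remarks}\label{S:concl}

1) The theorem does not cover $G_2$, or any simply connected group. A $G_2$-bundle is an $SO(7)$-bundle through the representation used in \cite{ShG2}. Its generic fibre has the form $\fm{a,b,c,ab,ac,bc,abc}$, for which \eqref{E:pi} is hyperbolic. Whether the moduli space of $G_2$-bundles is stably rational remains open.

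2) For $SO(2n)$ the dimensions of the forms $\vp_e$ are even. The analog of $\Ga$ would then be an $n$-graph with all its edges doubled. Seymour's generalization of Fulkerson's conjecture \cite{Se} predicts that such a graph is a sum of perfect matchings, and so has splittings. Thus the even orthogonal groups seem to need a different argument.

3) We do not expect the bound $30n-14$ to be sharp. Nothing is claimed for smaller genera or for curves defined over $\Qb$.

\appendix

\section{Proof of Theorem \ref{T:graph}}\label{S:A}

\subsection{Splittings of the Petersen graph}
The Petersen graph $P$ has vertices $u_i,u_i'$ ($i\in\Z/5$) and edges $u_iu_{i+1}$, $u_i'u_{i+2}'$, $u_iu_i'$. Every edge lies in a perfect matching, and every perfect matching is carried to $\{u_iu_i'\}$ by an automorphism. Given a perfect matching $J$, put the weight $N-2$ on $J$ and the weight $1$ on the other edges.

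\begin{lemma}\label{L:pet}
Every splitting of this weighted graph is constant on the ten edges outside $J$.
\end{lemma}

\begin{proof}
Let $J=\{u_iu_i'\}$. Call an edge outside $J$ black if $l_e=1$. Since $l$ has sum $N'$ at each vertex, $u_i$ and $u_i'$ lie on the same number of black edges. Replacing $l$ by $k-l$ if necessary, we may assume that at most two of the edges $u_iu_{i+1}$ are black. If none is, there are no black edges at all. Up to symmetry, three cases remain.

If only $u_1u_2$ is black among them, then $u_1'u_2'$ must be a black edge. But these vertices are not adjacent.

If $u_1u_2$ and $u_2u_3$ are black, then $u_2'u_4'$ is black. But $u_4$ lies on no black edge.

If $u_1u_2$ and $u_3u_4$ are black, the other black edges are $u_1'u_3'$ and $u_2'u_4'$. For $S=\{u_1,u_5,u_4,u_4',u_1'\}$, the cut $\partial S$ consists of these four edges and $u_5u_5'$. No black edge meets $u_5$. Hence $(k-l)(\partial S)=N-N'-2$, contrary to \eqref{E:split}.
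\end{proof}

\subsection{The graph $\Ga$}
Delete a vertex of $P$, keeping its edges $w_1,w_2,w_3$ as dangling edges. Take two copies $P',P''$ of the result. Weight $P'$ by a perfect matching containing $w_3$, and $P''$ by one containing $w_1$.

In each copy, replace the dangling edge of weight $N-2$ by three dangling edges of weights $1,1,N-4$. The first keeps its name, and the other two are called \emph{auxiliary}. Join $w_i$ of $P'$ to $w_i$ of $P''$, for $i=1,2,3$. Attach the auxiliary edges of $P'$ to a new vertex $v'$, and those of $P''$ to a new vertex $v''$. Give each of $v',v''$ three dangling edges of weight $1$, called \emph{legs}. The result is a \emph{block}. It has $20$ vertices, $31$ edges and $6$ legs.

In any weighted graph containing a block, a splitting is constant on the six legs. Indeed, contract all vertices outside $P'$ to one vertex, and merge the three edges which replaced $w_3$. This gives the weighted Petersen graph. Each odd set of its vertices is an odd subset of $P'$ or the complement of one, so $l$ induces a splitting of it. By Lemma~\ref{L:pet}, $l(w_1)=l(w_2)$. In the same way $P''$ gives $l(w_2)=l(w_3)$. Let $\epsilon\in\{0,1\}$ be the common value.

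The set $P'$ has nine vertices and $k(\partial P')=N$. Hence $l(\partial P')=N'=l(\partial v')$. These two cuts share the auxiliary edges. So $l$ has sum $3\epsilon$ on the three legs at $v'$, and equals $\epsilon$ on each of them. The same holds at $v''$.

Now start with two vertices $o,o'$ joined by $N$ edges $E,E',E_1,\dots,E_{N-2}$ of weight $1$. For $j=1,\dots,N-2$, cut $E,E',E_j$ and insert a block $B_j$, with $v'$ on the side of $o$. Thus $E$ and $E'$ pass through $B_1,\dots,B_{N-2}$ in turn. This is the graph $\Ga$.

It is connected, and its valences are at least $3$. It has $2+20(N-2)$ vertices and $N+34(N-2)$ edges, so its first Betti number is $15N-29$.

Consecutive blocks share legs, and every edge at $o$ is a leg. So a splitting would be constant on the $N$ edges at $o$. This gives $N'=0$ or $N'=N$, and proves $1^\circ$.

\subsection{The field}
Fix a $2$-adic valuation of $\Qb$, and take its Gauss extension to $\Qb(u,b_1,\dots,b_{N-2})$. Let $F_0$ be the henselization and $O$ its valuation ring. The residue field is $\overline{\FF}_2(\bar u,\bar b_1,\dots,\bar b_{N-2})$, with independent variables $\bar u,\bar b_j$. Put
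\[
a=1+4u,\qquad q=\fm{1,a,b_1,\dots,b_{N-2}}.
\]
Then $\pi(q)=\fm{1,a}\otimes\bigotimes_j\fm{1,b_j}$, and $\fm{1,a}\cong X^2+XY-uY^2$. So $\pi(q)$ has a model over $O$ with reduction
\[
\sum_{I\subset\{1,\dots,N-2\}}\Bigl(\prod_{j\in I}\bar b_j\Bigr)\bigl(X_I^2+X_IY_I+\bar uY_I^2\bigr).
\]
The binary form here is anisotropic over $\overline{\FF}_2(\bar u)$. Hence the lowest monomials in the $\bar b_j$ of distinct nonzero summands have different exponents modulo $2$, and cannot cancel. So the reduction is anisotropic. A primitive isotropic vector over $O$ would reduce to a nonzero isotropic vector. Therefore $\pi(q)\ne0$.

\subsection{Forms on the Petersen graph}
\begin{lemma}\label{L:dyadic}
For every $b\in O^*$ there are elements $y_w\in F_0^*$, indexed by the edges of $P$, such that $\fm{y_w,y_{w'},y_{w''}}\cong\fm{a,b,ab}$ for the three edges at each vertex.
\end{lemma}

\begin{proof}
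We use the following model of $P$. The edges are the $15$ nonzero vectors of $\FF_4^2$. The vertices are the triples $\{w,w',w+w'\}$ with $\det(w,w')=1$.

To check it, note that three distinct points of $\PP^1(\FF_4)$ have representatives with zero sum, unique up to a common factor. Exactly one choice of the factor gives determinant $1$. So the vertices correspond to triples of the five points, or to the complementary pairs. Each $w$ lies in two vertices, and their pairs are disjoint. This is the Kneser description of $P$.

For $X,Y$ in the residue field, let $D(X,Y)$ be the central simple algebra with generators $\xi,\eta$ and relations
\[
\xi^2=X,\qquad \eta^2=Y,\qquad \xi\eta+\eta\xi=1.
\]
Let $\lambda,\mu,\lambda',\mu'\in\FF_4$ satisfy $\lambda\mu'+\lambda'\mu=1$. The generators $\lambda\xi+\mu\eta+\sqrt{\lambda\mu}$ and $\lambda'\xi+\mu'\eta+\sqrt{\lambda'\mu'}$ show that
\begin{equation}\label{E:D}
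D(X,Y)\cong D(\lambda^2X+\mu^2Y,\ \lambda'^2X+\mu'^2Y).
\end{equation}

We now reduce two quaternion algebras over $F_0$, with standard generators $i,j$. In the algebra $(1+2X,1+2Y)$, where $X,Y\in O$, put $\xi=(i-1)/\sqrt2$ and $\eta=(j-1)/\sqrt2$. Then
\[
\xi^2=X-\sqrt2\,\xi,\qquad \eta^2=Y-\sqrt2\,\eta,\qquad \xi\eta+\eta\xi=-1-\sqrt2\,(\xi+\eta).
\]
So $1,\xi,\eta,\xi\eta$ span an Azumaya order with reduction $D(\bar X,\bar Y)$. In the algebra $(a,b)$ put $\xi=\frac12(i-1)j^{-1}$ and $\eta=j$. Then
\[
\xi^2=-u/b,\qquad \eta^2=b,\qquad \xi\eta+\eta\xi=-1.
\]
This gives an Azumaya order with reduction $D(\bar u/\bar b,\bar b)$.

For $w=(\lambda,\mu)$ put $y_w=1+2X_w$, where $X_w=\tilde\lambda^2u/b+\tilde\mu^2b$. Here $\tilde\lambda,\tilde\mu$ are lifts of $\lambda,\mu$ to $\Z[\omega]$, with $\omega^2+\omega+1=0$. At each vertex $v$ the sum of the three $X_w$ lies in $2O$. So the product $\varepsilon_v$ of the three $y_w$ lies in $1+4O$.

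The product of all the $\varepsilon_v$ is a square, and $P$ is connected. Solving along a spanning tree, we find $h_w\in1+4O$ with $\prod_{w\ni v}h_w\equiv\varepsilon_v$ modulo squares, for all $v$. Replace $y_w$ by $h_wy_w$. This does not change $\bar X_w$, and now $y_wy_{w'}y_{w''}$ is a square at each vertex.

By \eqref{E:D}, the orders in $(y_w,y_{w'})$ and in $(a,b)$ have isomorphic reductions. Azumaya algebras over a henselian local ring are determined by their reductions. So the two quaternion algebras are isomorphic. Their pure norm forms are $\fm{y_w,y_{w'},y_{w''}}$ and $\fm{a,b,ab}$.
\end{proof}

\subsection{Forms on $\Ga$}
Put the forms $\fm{1}$, $\fm{a}$, $\fm{b_j}$ on all the pieces of $E$, $E'$, $E_j$ respectively.

For the block $B_j$, write $q=\fm{1,a,b_j}\perp\beta_1\perp\beta_2$, with $\dim\beta_1=1$ and $\dim\beta_2=N-4$. Put $\beta_1,\beta_2$ on the auxiliary edges. Take the $y_w$ of Lemma~\ref{L:dyadic} for $b=b_j$. On an edge $w$ of $P'$ or $P''$ put $\fm{ab_jy_w}$ if its weight is $1$, and $\fm{ab_jy_w}\perp\beta_1\perp\beta_2$ if its weight is $N-2$.

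Since $\fm{ab_j}\fm{a,b_j,ab_j}\cong\fm{1,a,b_j}$, the relation \eqref{E:system} holds at every vertex. Finally, scale all the forms by $\det q$. As $N$ is odd, this makes $\det q=1$, and it does not change $\pi(q)$. Assertion $2^\circ$ is proved.

\section{Proof of Lemmas \ref{L:res}, \ref{L:exist}}\label{S:B}

\subsection{Proof of Lemma \ref{L:res}}\label{SS:res}
The bundle $V$ is defined over $L_m$ for some $m$, which we may replace by a multiple. Put $\varpi=t^{1/m}$. Extend $\X$ to the valuation ring of $L_m$ and take the minimal resolution. This inserts a chain of $m-1$ lines at each node $e$, and their valuations are the $\nu_{e,i/m}$. The special fibre is reduced and nodal. It is defined over $\Qb$, together with its nodes and with local parameters at them.

Put $\theta=\fm{1,\varpi}q_V$. Then $\fm{\varpi}\theta=\theta$, and $\theta$ has zero second residue along every horizontal divisor. Along a component $Y$ of the special fibre, its second residue with respect to $\varpi$ is the reduction $\eta_Y\in W(\ka(Y))$ of $q_V$.

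We apply the reciprocity law for second residues on a regular local ring of dimension two, that is, the fact that the Gersten--Witt sequence is a complex \cite{BW}. Signs play no role, since $-1$ is a square.

At a smooth point of the special fibre, the law says that $\eta_Y$ has zero second residue. At a node write $\varpi=xy$, with $Y=\{y=0\}$ and $Y'=\{x=0\}$. The law gives $\partial_x\partial_y=\partial_y\partial_x$ on $\theta$ and on $\fm{x}\theta=\fm{y}\theta$. We have
\[
\partial_y\theta=\fm{x}\eta_Y,\quad \partial_x\theta=\fm{y}\eta_{Y'},\qquad
\partial_y(\fm{x}\theta)=\eta_Y,\quad \partial_x(\fm{y}\theta)=\eta_{Y'}.
\]
Hence $\eta_Y$ and $\eta_{Y'}$ have the same first residue and the same second residue at the node. These residues do not depend on the choice of parameters over $\Qb$, since nonzero constants are squares.

Each component $Y$ is a projective line. Choose a coordinate $\xi$ on it for which the nodes are finite points $\xi_i\in\Qb$. By Milnor's theorem,
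\[
\eta_Y=\eta_0+\sum_i\fm{\xi-\xi_i}\eta_i,\qquad \eta_0,\eta_i\in W(\ka).
\]
The second residue at infinity vanishes, so $\sum_i\eta_i=0$. The first and second residues at $\xi_i$ are therefore $\eta_0+\eta_i$ and $\eta_i$. Their sum is $\eta_0$. As the special fibre is connected, $\eta_0$ is the same for all components. Call it $q$.

On an inserted line there are two nodes, and the two pairs of residues coincide. So one pair $(\vp_e,\psi_e)$ occurs at all the nodes of the chain over $e$. With the nodes placed at $0$ and $\infty$, the reduction on each line of the chain is $\vp_e+\fm{\xi}\psi_e$. The pair can be read off from $X_v$, so it does not depend on $m$. This proves $1^\circ$ and $2^\circ$. The relation $\sum_i\eta_i=0$ on $X_v$ is $3^\circ$.

\subsection{Proof of Lemma \ref{L:exist}}\label{SS:exist}
Let $q,\vp_e$ be the system of Theorem~\ref{T:graph}, and put $\tau=t^{1/2}$. Over $\Qb[[\tau]]$ there is a twisted curve $\tilde\X$ with coarse space $\X$, which has stabilizer $\mu_2$ exactly at the nodes corresponding to the edges of $\Ga$ \cite{Ol}. Near such a node it is the quotient of $x^{1/2}y^{1/2}=\tau$ by the simultaneous change of sign of $x^{1/2}$ and $y^{1/2}$.

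\emph{Construction.} For an edge $e$ of $\Ga$ at $v$, let $\ell_{v,e}$ be the orthogonal line bundle on the orbifold line over $X_v$ with holonomy $-1$ at every orbifold point except $e$. It exists because the number of these points is even. Over $F_0$ put
\[
V_v=\bigoplus_{e}\vp_e\otimes\ell_{v,e},
\]
the sum being over the edges of $\Ga$ at $v$. Its determinant is trivial, since $\det q=1$ and every $N-k_e$ is even. Fix an orientation of it.

At an idle node the fibre of $V_v$ is $q$. At a node $e$ of $\Ga$ it is $\vp_e\perp\psi_e$, where $\mu_2$ acts by $1$ on $\vp_e$ and by $-1$ on $\psi_e$. By Witt cancellation, the complement $\psi_e$ of $\vp_e$ in $q$ is the same for both ends of $e$. So we can glue the $V_v$ by equivariant isometries $\gamma_e$. As $N$ is odd, we can make them preserve orientations by changing their signs.

The resulting bundle on the special fibre lifts to $\tilde\X$ over $F_0[[\tau]]$. Indeed, the obstructions lie in $H^2$ of a coherent sheaf on a tame stack of dimension one, which vanishes. The formal lift is algebraic by the existence theorem \cite[Appendix A]{AV}. Let $V$ be the generic fibre of a lift.

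Over the completed local ring at a node, an equivariant orthogonal bundle is constant, by Hensel's lemma. So over the fraction field of the completed local ring of the coarse space,
\[
q_V\cong\vp_e\perp\fm{x}\psi_e\quad\text{for $e$ in $\Ga$},\qquad q_V\cong q\quad\text{for idle $e$}.
\]
The valuations $\nu_{e,\rho}$ extend to this field by the same formula. Hence the classes of Lemma~\ref{L:res} are the given ones, and $V$ is special.

\emph{The two topological types.} Choose an edge $e_0$ of $\Ga$ lying on a cycle. Let $h$ be the product of a reflection of $\vp_{e_0}$ and a reflection of $\psi_{e_0}$. Repeat the construction with $\gamma_{e_0}h$ in place of $\gamma_{e_0}$. We obtain another special bundle $V'$, and we claim that $w_2(V')\ne w_2(V)$.

The stack of bundles on $\tilde\X$ is smooth over the base. So $w_2$ of a lift depends only on the connected component of the special fibre of this stack which contains the glued bundle. We may therefore pass to the algebraic closure of $F_0$, where all the forms are sums of squares. There we deform the $\gamma_e$ to signed permutation matrices, and $h$ to a diagonal matrix.

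Both bundles now come from finite \'etale covers of the special fibre, and these covers lift to $\tilde\X$. So we may take $V$ and $V'$ flat with finite monodromy. Choose standard generators $A_i,B_i$ of the fundamental group of the smoothed curve, with $A_1$ the vanishing cycle of $e_0$. The monodromy along $A_1$ is the involution $\sigma$ equal to $1$ on $\vp_{e_0}$ and to $-1$ on $\psi_{e_0}$. The two monodromy representations agree on the generators, except that the image of $B_1$ is multiplied by $h$.

The class $w_2$ is the product of the commutators of the lifts to $Spin(N)$ of the images of $A_i,B_i$. In the Clifford algebra, $\sigma$ lifts to a product $e_1\cdots e_{N-k_{e_0}}$ of an even number of orthonormal vectors of $\psi_{e_0}$. The element $h$ lifts to $e'e_1$, with $e'$ in $\vp_{e_0}$. These two lifts anticommute. Hence the first commutator changes sign, and $w_2(V')\ne w_2(V)$.

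\end{document}
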